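\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amsthm,amssymb,mathtools,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\SDP}{\mathrm{SDP}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\EMD}{EMD}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
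\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Linear Programming Is Optimal among Lipschitz Continuous\\
Algorithms for Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent An optimization algorithm is hard to use on changing data if one small edit can
rearrange much of its output. Liu, Velegkas, Yoshida, and Zhou designed pointwise Lipschitz
continuous graph algorithms by stably solving and rounding linear programs (LPs). We prove
that, for constraint satisfaction problems (CSPs), no method has a better worst-case
approximation guarantee than linear programming unless it is polynomially unstable.

Our main result is a dichotomy for \emph{every} finite Max-CSP. Any guarantee below the
integrality gap of the basic LP is attained in polynomial time with constant sensitivity, and
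with constant pointwise Lipschitz constant once the weights are normalized. Any guarantee above
it forces the Lipschitz constant, and even the average sensitivity, to be $n^{\Omega(1)}$. The
lower bound is unconditional, allows unlimited computation, and holds at bounded degree. In
particular, a stable algorithm cannot beat ratio $1/2$ for maximum cut and, by a reduction,
cannot beat ratio $2$ for vertex cover. We also determine the cost of semidefinite programming.
For every Max-CSP, the guarantee of the basic SDP is attainable with sensitivity
$\tilde O(\sqrt n)$, and the exponent $1/2$ is optimal already for maximum cut. The lower bounds
use no PCP machinery. They come from integration by parts in a planted model with a continuous
symmetry.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\clearpage

\section{Introduction}
When a solution is recomputed after every change to the data, each difference between the old
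solution and the new one has a cost. Two related lines of work measure this cost. The
\emph{sensitivity} of an algorithm~\cite{VY21} is the expected number of output coordinates that
change when an edge is deleted. The \emph{pointwise Lipschitz constant}~\cite{KY23} is the same
quantity per unit of change in the edge weights.

Suppose, for example, that we split jobs between two machines so as to separate as many
conflicting pairs as possible. This is the maximum cut problem. A random split separates half of
the pairs and never has to be revised. The Goemans--Williamson algorithm~\cite{GW95} has ratio
$0.878$, but it comes with no bound on how many jobs move when one new conflict is reported. Can
a stable algorithm achieve ratio $0.51$?

Liu, Velegkas, Yoshida, and Zhou~\cite{LVYZ24}, building on~\cite{KY23}, developed a general way
to design stable algorithms: compute a stable solution to an LP relaxation, and then round it
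stably. They obtained a tight trade-off for minimum $S$-$T$ cut and called for tight trade-offs
for further problems, with the aim of learning which problems have stable near-optimal solutions.
Recent lower bounds~\cite{FY26,FHY26,YZ26,WY26} show that many problems do not. For maximum cut,
however, these bounds concern ratio $1-\eps$ for a small constant $\eps$, and for vertex cover
they concern ratio $1+\eps$. The known algorithms of constant sensitivity have ratios $1/2$
and $2$.

We find the exact threshold for every constraint satisfaction problem. It is the integrality gap
of the basic LP.

\subsection{Our Results}
A Max-CSP is specified by a finite alphabet and a finite set $\F$ of payoff functions with values
in $[0,1]$. An instance has $n$ variables and $m$ weighted constraints of total weight $W$. The
value of an assignment is its weighted average payoff. A \emph{$(c,s)$-approximation} outputs an
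assignment of expected value at least $s$ whenever the optimum is at least $c$. Let $S_{\LP}(c)$
be the infimum of the optimum over instances whose basic LP value is at least $c$, and define
$S_{\SDP}(c)$ in the same way for the basic SDP. Formal definitions appear in
Section~\ref{sec:prelim}.

\subsubsection{The LP Threshold}
\begin{theorem}[Informal; see Theorems~\ref{thm:lp-alg} and~\ref{thm:lp-lb} and
Corollary~\ref{cor:dichotomy}]\label{thm:main}
Fix any Max-CSP and any $c\in(0,1)$.
\begin{enumerate}[(a)]
\item If $s<S_{\LP}(c)$, there are polynomial-time $(c,s)$-approximations with pointwise
Lipschitz constant $O(n/W)$ on weighted instances and with sensitivity $O(1)$ on unweighted
instances. No degree bound is needed.
\item If $s>S_{\LP}(c)$, every $(c,s)$-approximation has pointwise Lipschitz constant
$n^{\Omega(1)}$ on some bounded-degree instance with all weights $\Theta(1)$ and $W=\Theta(n)$.
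It also has average sensitivity $n^{\Omega(1)}$ on some unweighted bounded-degree instance.
\end{enumerate}
The same dichotomy holds for approximation ratios, with threshold
$\alpha_{\LP}=\inf_I \OPT(I)/\LP(I)$.
\end{theorem}

Thus relaxing the stability requirement from $O(1)$ to $n^{o(1)}$ does not improve the threshold
ratio of any Max-CSP. A problem has such stable $(1-\eps)$-approximations for all $\eps>0$ if and
only if its basic LP is exact. A reduction also gives the threshold for vertex cover, which has a
$2$-approximation of constant sensitivity~\cite{CHK16,VY21}.

\begin{corollary}[Informal; see Corollary~\ref{cor:vc}]
For every $\eps>0$, every $(2-\eps)$-approximation for minimum vertex cover has sensitivity
$n^{\Omega(1)}$, even on bounded-degree graphs.
\end{corollary}

Table~\ref{tab:thresholds} lists some of the resulting thresholds.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
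\toprule
Problem & Threshold ratio & Reference\\
\midrule
Any Max-CSP & $\alpha_{\LP}$ & Corollary~\ref{cor:dichotomy}\\
Max-Cut, Max-DiCut, Max-E3LIN & $1/2$ & Section~\ref{sec:consequences}\\
Max-2SAT & $3/4$ & Section~\ref{sec:consequences}\\
Max-E3SAT & $7/8$ & Section~\ref{sec:consequences}\\
Unique games with $q$ labels & $1/q$ & Section~\ref{sec:consequences}\\
Three-terminal cut, with additive error $\eps W$ & $12/11$ & Section~\ref{sec:consequences}\\
Minimum vertex cover & $2$ & Corollary~\ref{cor:vc}\\
\bottomrule
\end{tabular}
\caption{Every ratio weaker than the threshold is attainable with sensitivity $O(1)$. Every
stronger ratio requires sensitivity $n^{\Omega(1)}$ (for three-terminal cut, once $\eps$ is small
enough).}
\label{tab:thresholds}
\end{table}

\subsubsection{Semidefinite Programming}
By Theorem~\ref{thm:main}, the advantage of semidefinite programming over linear programming
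costs polynomial instability. We determine the exponent of this cost in the worst case.

\begin{theorem}[Informal; see Theorems~\ref{thm:sdp-alg} and~\ref{thm:sdp-lb}]
For every Max-CSP, every $c\in(0,1)$, and every $s<S_{\SDP}(c)$, there is a polynomial-time
$(c,s)$-approximation with sensitivity $O(\sqrt{n\log(nm)})$. For every $\gamma>0$, there are $c$
and $s<S_{\SDP}(c)$ such that every $(c,s)$-approximation for Max-Cut has average sensitivity at
least $n^{1/2-\gamma}$.
\end{theorem}

In particular, ratio $0.878$ for Max-Cut is attainable with sensitivity $O(\sqrt{n\log n})$ on
simple graphs. To our knowledge, no ratio above $1/2$ was previously known to be attainable with
sensitivity $o(n)$ on general graphs.

\section{Technical Overview}
We first describe the lower bound framework, which is the main new ingredient, and then its
application to general CSPs and the two algorithms.

\subsection{Decorrelation Framework (Section~\ref{sec:framework})}
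\subsubsection{Prior Works \& Challenges}
The lower bound of~\cite{LVYZ24} exhibits two nearby inputs whose good solutions are far apart.
Such an argument cannot handle a constant additive gap in the normalized value, because a good
solution stays good until a constant fraction of the weight has changed. The bounds
of~\cite{FY26,FHY26} create a gap by adapting PCP reductions. A reduction that also proves
NP-hardness cannot reach ratio $0.51$ for Max-Cut unless $\mathrm P=\mathrm{NP}$. We need
instances that are easy for efficient algorithms but hard for stable ones.

\subsubsection{Our Approach}
Fix a pseudorandom graph of large constant degree and logarithmic girth. Give each vertex a
hidden uniform angle $\theta_u\in\R/\Z$, and keep each edge $uv$ independently with probability
\[
p_{uv}=\tfrac12+g_{uv},\qquad g_{uv}=-b\cos 2\pi(\theta_u-\theta_v),
\]
for a small constant $b$. Any half-circle gives a cut of value $1/2+\Omega(b)$. Conversely, any
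cut of value noticeably above $1/2$ must correlate with the angles.

To correlate with $\theta_u$, the expected output must respond when $\theta_u$ moves. That
response passes through the edges at $u$. Since $\partial_u g_{uv}=-\partial_v g_{uv}$,
integration by parts converts the response through $uv$ into a response to $\theta_v$, which
passes through the edges at $v$. The expected output is multilinear in the edge probabilities, so
this process never returns along $uv$. After $t$ steps we have an exact expansion over
non-backtracking walks of length $t$.

Each step multiplies a term by at most $\rho=\max|g_e|/\min(p_e,1-p_e)<1$. There are
exponentially many walks, but they end at \emph{different} edges, and we charge each walk to the
influence of its last edge. A constant correlation therefore requires total influence
$\Omega(\rho^{-t})$, which is $n^{\Omega(1)}$ for $t=\Theta(\log n)$. For small $b$ we have
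$\rho=O(b)$, the degree $D$ can be close to $b^{-2}$, and $t$ can be close to $\log_D n$. This
gives the exponent $1/2$.

\subsection{General CSPs (Section~\ref{sec:lp-lb})}
Take an LP solution whose probabilities are multiples of $1/r$. Each of its local distributions
can be sampled by picking one uniform index in $[r]$ and sending a permuted copy of it to each
variable. We encode the index as the position of the smallest coordinate of a point in the torus
$(\R/\Z)^r$. This turns an arbitrary LP solution into a planted model with a continuous symmetry
on each constraint. A small constant added to each probability makes $\rho<1$. A stable algorithm
then cannot correlate with the hidden points, and its output behaves like an independent random
assignment to the original gap instance.

\subsection{Algorithms (Sections~\ref{sec:lp} and~\ref{sec:sdp})}
For the LP, we compare two gradient trajectories, as in~\cite{HRS16,LVYZ24}. We stop after a
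constant number of steps and measure distance in a degree-weighted $\ell_1$ norm, which avoids
the factor $\sqrt n$ lost in passing from $\ell_2$ to $\ell_1$. For the SDP, we regularize by the
von Neumann entropy, which is familiar from matrix multiplicative weights~\cite{AK07}. Its strong
concavity controls the square root of the Gram matrix, and hence the vectors themselves. Both
algorithms round by the variable folding of Raghavendra and Steurer~\cite{RS09}. We make folding
stable with a randomly shifted grid and the exponential mechanism~\cite{MT07}.

\section{Related Work}
\paragraph{Sensitivity Lower Bounds.}
Fleming and Yoshida~\cite{FY26} proved that $(1-\eps)$-approximate Max-Cut and
$(1+\eps)$-approximate vertex cover require sensitivity $n^{\Omega(1)}$ for some $\eps>0$.
Fleming, Hopkins, and Yoshida~\cite{FHY26} extended the method to low-soundness label cover and
showed that $\ln\Delta$ is the threshold for dominating set at degree $\Delta$. Yoshida and
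Zhang~\cite{YZ26} used locally testable codes to obtain $\Omega(n)$ bounds for
$(1-\eps)$-approximating Max-E3LIN, Max-E3SAT, and Max-Cut. Wang and Yoshida~\cite{WY26} gave a
dichotomy for the average sensitivity of $(1-\eps)$-approximation on satisfiable Boolean CSP
instances. Our theorems do not subsume the linear bounds or the results for satisfiable
instances. They locate the threshold for every alphabet, every payoff family, and every $c<1$.

\paragraph{The Basic LP in Other Models.}
Yoshida~\cite{Yos11} showed that the basic LP determines constant-time approximability of
bounded-degree CSPs. His algorithm also combines an LP solver with folding, and it is the closest
predecessor of Theorem~\ref{thm:lp-alg}. The same LP governs streaming
algorithms~\cite{FMW25,STV26}. From these works we take the idea of replacing each variable of a
gap instance by a cloud of copies. Their lower bounds limit what an algorithm can read or
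remember, whereas our algorithms see the whole input. Raghavendra~\cite{Rag08} related
polynomial-time approximability to the basic SDP through unique games.

\paragraph{Planted Models.}
The circle model above is a form of angular synchronization~\cite{Sin11}. Integration by parts
along a continuous symmetry is the principle behind Ward identities in statistical
mechanics~\cite{AS80}, and expansions over walks are a standard route to correlation
decay~\cite{Wei06}. In our setting the correlations do not decay. The expansion instead bounds
the correlation of an arbitrary estimator by its $\ell_1$ influence.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
Fix an alphabet $\Sigma$ of size $q\ge2$, an integer $k\ge2$, and a finite family $\F$ of
functions $f:\Sigma^j\to[0,1]\cap\mathbb Q$ with $1\le j\le k$. We assume that no member of $\F$
is identically zero and that some member takes the value $1$.

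A \emph{constraint} $e$ consists of a payoff $f_e\in\F$ and a tuple of distinct variables. We also
write $e$ for its set of variables. An \emph{unweighted instance} $H=(V,E)$ has $n$ variables and
a multiset of $m$ constraints, and its \emph{subinstances} are obtained by deleting constraints.
A \emph{weighted instance} is a pair $I=(H,w)$ with $w\in\R^E_{\ge0}$ and $W=\|w\|_1>0$. We write
\[
\val_w(x)=\frac1W\sum_{e\in E}w_ef_e(x),\qquad \OPT(I)=\max_{x\in\Sigma^V}\val_w(x),\qquad
\deg_w(v)=\sum_{e\ni v}w_e .
\]
The \emph{girth} of $H$ and the \emph{distance} between two variables are half of the
corresponding quantities in the bipartite incidence graph. For graphs these are the usual
notions. Unless we say otherwise, asymptotic notation hides dependence on $\F$ and on fixed
accuracy parameters. Logarithms are natural. Running times assume real arithmetic and access to
uniform and Gaussian samples.

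\subsection{Relaxations}
A solution to the \emph{basic LP} consists of a distribution $y_v$ on $\Sigma$ for each variable
and a distribution $\nu_e$ on $\Sigma^e$ with marginals $(y_v)_{v\in e}$ for each constraint. Its
value is $W^{-1}\sum_ew_e\E_{\nu_e}f_e$, and $\LP(I)$ is the maximum value.

A \emph{vector solution} consists of vectors $b_0$ and $(b_{v,a})_{v\in V,a\in\Sigma}$ together
with distributions $\nu_e$ on $\Sigma^e$. Its value is given by the same formula. Let $X_e$ be the
Gram matrix of $b_0,(b_{v,a})_{v\in e,a\in\Sigma}$. Let $M(\nu_e)$ be the second moment matrix of
$(1,(\one[x_v=a])_{v\in e,a\in\Sigma})$ under $x\sim\nu_e$. The solution is \emph{$\xi$-feasible}
if $\|X_e-M(\nu_e)\|_{\max}\le\xi$ for all $e$. The \emph{basic SDP} value $\SDP(I)$ is the maximum
value of a $0$-feasible solution. We have $\OPT\le\SDP\le\LP$. For $c\le1$, put
\[
S_{\LP}(c)=\inf\{\OPT(I):\LP(I)\ge c\},\qquad S_{\SDP}(c)=\inf\{\OPT(I):\SDP(I)\ge c\}.
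\]
Both functions are nondecreasing. Taking weighted disjoint unions shows that they are convex, so
they are continuous at every $c<1$.

\subsection{Stability}
For distributions on $\Sigma^V$, the earth mover's distance $\EMD$ is the minimum expected Hamming
distance over all couplings. The \emph{pointwise Lipschitz constant}~\cite{KY23} of a randomized
algorithm $\A$ at $(H,w)$ is
\[
\limsup_{\tilde w\to w}\frac{\EMD(\A(H,w),\A(H,\tilde w))}{\|w-\tilde w\|_1}.
\]
The \emph{sensitivity} and the \emph{average sensitivity}~\cite{VY21} of $\A$ on an unweighted
instance $H$ are the maximum and the mean of $\EMD(\A(H),\A(H-e))$ over $e\in E$. We prove lower
bounds for these notions together.

\begin{definition}\label{def:hard}
An unweighted instance $H$ is \emph{$K$-hard for $(c,s)$ with floor $\eta$} if both of the
following hold.
\begin{enumerate}[(a)]
\item Every $(c,s)$-approximation for the subinstances of $H$ has average sensitivity greater than
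$K$ on one of them.
\item Every $(c,s)$-approximation for the instances $(H,w)$ with $w\in[\eta,1]^E$ has pointwise
Lipschitz constant greater than $K$ at one of them.
\end{enumerate}
The algorithms may depend on $H$ and may use unlimited computation.
\end{definition}

\section{Organization of the Rest of the Paper}
\begin{itemize}
\item Section~\ref{sec:framework} bounds the correlation of a stable algorithm with hidden
variables.
\item Section~\ref{sec:lp} proves the LP dichotomy and its consequences.
\item Section~\ref{sec:sdp} gives the SDP algorithm and shows that its exponent is optimal.
\item Appendix~\ref{sec:tools} contains two random constructions and a robustness lemma for the
SDP.
\end{itemize}

\section{Decorrelation of Stable Algorithms}\label{sec:framework}
Let $\T=(\R/\Z)^r$, with characters $\chi_\kappa(z)=\exp(2\pi\mathrm i\langle\kappa,z\rangle)$ for
$\kappa\in\Z^r$. Integrals are taken against the uniform probability measure. For
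$\theta\in\T^V$, let $\partial_{v,i}$ denote the derivative in the $i$-th coordinate of
$\theta_v$.

\begin{definition}
A \emph{$(\rho,B)$-planting} on $H=(V,E)$ is a family of smooth functions $p_e=c_e+g_e$ from
$\T^e$ to $(0,1)$, with $c_e$ constant, such that the following hold for each $e\in E$.
\begin{enumerate}[label=(P\arabic*)]
\item For every $u\in e$ and $i\in[r]$, there are indices $(i_v)_{v\in e}$ with $i_u=i$ and
$\sum_{v\in e}\partial_{v,i_v}g_e=0$.
\item $|g_e|\le\rho\min(p_e,1-p_e)$ everywhere.
\item All first partial derivatives of $g_e$ are at most $B$ in absolute value.
\end{enumerate}
\end{definition}

A planting defines a random pair $(\theta,Y)$. The point $\theta$ is uniform in $\T^V$. Given
$\theta$, the bits $Y_e\in\{0,1\}$ are independent with means $p_e(\theta)$. For a randomized map
$\A:\{0,1\}^E\to\Sigma^V$, define
\[
\Inf(\A)=\sum_{e\in E}\E_Y\,\EMD\bigl(\A(Y^{e\gets1}),\A(Y^{e\gets0})\bigr),
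\]
where $Y^{e\gets b}$ is $Y$ with coordinate $e$ set to $b$.

A \emph{walk of length $j$} from $u$ is a sequence $(v_0=u,e_1,v_1,\dots,v_{j-1},e_j)$ that is a
non-backtracking walk in the incidence graph. Thus $v_{l-1}$ and $v_l$ are distinct variables of
$e_l$, and $e_{l+1}\ne e_l$.

\begin{theorem}\label{thm:decor}
Let $H$ have girth greater than $t\ge1$ and carry a $(\rho,B)$-planting. Suppose that for every
$u\in V$, at most $n_t$ variables are at distance less than $t$ from $u$, and at most $R$ walks of
length $t$ from $u$ end with any given constraint. Let $x\sim\A(Y)$. Then for every nonempty
$U\subseteq V$, $a\in\Sigma$, and $\kappa\ne0$,
\[
\E\Bigl|\frac1{|U|}\sum_{u\in U}\one[x_u=a]\,\chi_\kappa(\theta_u)\Bigr|^2
\le\frac{n_t+BR\rho^{t-1}\Inf(\A)}{|U|}.
\]
\end{theorem}

The main step concerns a single function $F:\{0,1\}^E\to\R$. Write
$D_eF(Y)=F(Y^{e\gets1})-F(Y^{e\gets0})$.

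\begin{lemma}\label{lem:walk}
Under the hypotheses of Theorem~\ref{thm:decor}, let $u,u'$ be at distance at least $t$, and let
$h(\theta)=\chi_\kappa(\theta_u)\overline{\chi_\kappa(\theta_{u'})}$. Then
\[
\bigl|\E[h(\theta)F(Y)]\bigr|\le\frac{BR\rho^{t-1}}{2\pi}\sum_{e\in E}\E|D_eF(Y)|.
\]
\end{lemma}

\begin{proof}
Let $\bar F(\theta)=\E[F(Y)\mid\theta]$. This is the multilinear extension of $F$ evaluated at
$p(\theta)$. Let $\bar F_{e_1\dots e_j}(\theta)$ be the mixed partial derivative of the extension
in coordinates $e_1,\dots,e_j$, also evaluated at $p(\theta)$. It vanishes if a coordinate is
repeated. By the chain rule,
\begin{equation}\label{eq:chain}
\partial_{v,i}\bar F_{e_1\dots e_j}=\sum_{e\ni v}(\partial_{v,i}g_e)\,\bar F_{e_1\dots e_je}.
\end{equation}
Choose $i_0$ with $\kappa_{i_0}\ne0$. Since $\partial_{u,i_0}h=2\pi\mathrm i\kappa_{i_0}h$,
integration by parts gives
\begin{equation}\label{eq:first}
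\bigl|\E[hF]\bigr|=\Bigl|\int h\bar F\Bigr|\le\frac1{2\pi}\Bigl|\int h\,\partial_{u,i_0}\bar F\Bigr|.
\end{equation}

We claim that for $1\le j\le t$,
\begin{equation}\label{eq:expansion}
\int h\,\partial_{u,i_0}\bar F
=\sum_{(v_0,e_1,\dots,v_{j-1},e_j)}\int h\,g_{e_1}\cdots g_{e_{j-1}}\,
(\partial_{v_{j-1},i_{j-1}}g_{e_j})\,\bar F_{e_1\dots e_j}.
\end{equation}
The sum is over walks of length $j$ from $u$, and the index $i_{j-1}$ depends on the walk. The
case $j=1$ is~\eqref{eq:chain}. Suppose that the claim holds for some $j<t$, and consider one
term. By (P1), there are indices $i_j$, depending on $v_j$, with
\[
\partial_{v_{j-1},i_{j-1}}g_{e_j}=-\sum_{v_j\in e_j\setminus\{v_{j-1}\}}\partial_{v_j,i_j}g_{e_j}.
\]
By the girth assumption, $v_j\ne u$ and $v_j$ belongs to none of $e_1,\dots,e_{j-1}$. Also
$v_j\ne u'$, because $v_j$ is within distance $j<t$ of $u$. Hence $h\,g_{e_1}\cdots g_{e_{j-1}}$
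does not depend on $\theta_{v_j}$, and integration by parts turns the term into
\[
\sum_{v_j\in e_j\setminus\{v_{j-1}\}}\int h\,g_{e_1}\cdots g_{e_j}\;
\partial_{v_j,i_j}\bar F_{e_1\dots e_j}.
\]
Now apply~\eqref{eq:chain}. The summand with $e=e_j$ vanishes by multilinearity, and the other
summands correspond to the walks of length $j+1$ that extend the given one. This
proves~\eqref{eq:expansion}.

Take $j=t$. The constraints of each walk are distinct by the girth assumption, so
\[
\bar F_{e_1\dots e_t}(\theta)=\E\Bigl[D_{e_t}F(Y)\prod_{l<t}
\frac{Y_{e_l}-p_{e_l}}{p_{e_l}(1-p_{e_l})}\Bigm|\theta\Bigr].
\]
The $l$-th factor of the product has absolute value $1/p_{e_l}$ or $1/(1-p_{e_l})$. By (P2),
\[
|g_{e_1}\cdots g_{e_{t-1}}\bar F_{e_1\dots e_t}|\le\rho^{t-1}\E\bigl[|D_{e_t}F(Y)|\bigm|\theta\bigr].
\]
By (P3), each term of~\eqref{eq:expansion} is therefore at most $B\rho^{t-1}\E|D_{e_t}F(Y)|$ in
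absolute value. Each constraint occurs as $e_t$ at most $R$ times, and the lemma follows
from~\eqref{eq:first}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decor}]
Let $F_{uu'}(Y)$ be the probability that $\A(Y)$ gives label $a$ to both $u$ and $u'$. The
quantity to be bounded equals
\[
\frac1{|U|^2}\sum_{u,u'\in U}\E\bigl[\chi_\kappa(\theta_u)\overline{\chi_\kappa(\theta_{u'})}F_{uu'}(Y)\bigr].
\]
Pairs at distance less than $t$ contribute at most $n_t/|U|$. For fixed $Y$ and $e$, take an
optimal coupling $(x,x')$ of $\A(Y^{e\gets1})$ and $\A(Y^{e\gets0})$. Then
$|D_eF_{uu'}(Y)|\le\Pr[x_u\ne x'_u]+\Pr[x_{u'}\ne x'_{u'}]$. Summing gives
\[
\sum_{u,u'\in U}\sum_{e\in E}\E|D_eF_{uu'}(Y)|\le2|U|\Inf(\A).
\]
Applying Lemma~\ref{lem:walk} to the remaining pairs completes the proof.
\end{proof}

Both notions in Definition~\ref{def:hard} control $\Inf$. We identify $Y$ with the subinstance
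$\{e:Y_e=1\}$.

\begin{lemma}\label{lem:inf}
Suppose that $p_e\ge p_{\min}$ for all $e$.
\begin{enumerate}[(a)]
\item If $\A$ has average sensitivity at most $K$ on all subinstances of $H$, then
$\Inf(\A)\le mK/p_{\min}$.
\item If $\A$ has pointwise Lipschitz constant at most $K$ throughout $[\eta,1]^E$, then the map
$Y\mapsto\A(H,\eta\one+(1-\eta)Y)$ has $\Inf\le mK$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $\Delta_e=\EMD(\A(Y^{e\gets1}),\A(Y^{e\gets0}))$. Given $\theta$, this is independent
of $Y_e$. Hence $p_{\min}\Inf(\A)\le\E\sum_eY_e\Delta_e\le mK$.

For (b), let $(w_s)_{s\in[0,1]}$ be a segment in $[\eta,1]^E$. The function
$s\mapsto\EMD(\A(H,w_0),\A(H,w_s))$ is continuous, and its upper Dini derivative is at most
$K\|w_1-w_0\|_1$. Its value at $1$ obeys the same bound. Each of the $m$ terms of $\Inf$ is
therefore at most $K$.
\end{proof}

\section{The LP Threshold}\label{sec:lp}
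This section proves the two halves of the dichotomy.

\begin{theorem}\label{thm:lp-alg}
For every $\eps\in(0,1)$, there is a polynomial-time algorithm whose output on a weighted instance
$I$ has expected value at least $S_{\LP}(\LP(I)-\eps)-\eps$, and whose pointwise Lipschitz constant
is at most $2^{O(1/\eps^2)}\,n/W$. On unweighted instances, the same value is attainable with
sensitivity $2^{O(1/\eps^2)}$.
\end{theorem}

\begin{theorem}\label{thm:lp-lb}
For every weighted instance $I_0$ and every $\eps\in(0,1)$, there are $\delta,\eta,\Delta>0$ with
the following property. For all large $n$, some unweighted instance with $n$ variables, $\Theta(n)$
constraints, and maximum degree at most $\Delta$ is $n^\delta$-hard for
$(\LP(I_0)-\eps,\ \OPT(I_0)+\eps)$ with floor $\eta$.
\end{theorem}

In the proofs we lose constant multiples of $\eps$ and rescale at the end.

\subsection{Obtaining a Stable Fractional Solution}
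Let $\cP$ be the simplex of distributions on $\Sigma$. For $y\in\cP^e$, let $F_e(y)$ be the maximum
of $\E_\nu f_e$ over distributions $\nu$ with marginals $y$. Then
$W\cdot\LP(I)=\max_{y\in\cP^V}\sum_ew_eF_e(y_e)$. The function $F_e$ is concave. Changing each
coordinate of a sample from $\nu$ through an optimal coupling shows that
\begin{equation}\label{eq:Flip}
|F_e(y)-F_e(y')|\le\tfrac12\|y-y'\|_1\le\sqrt{kq}\,\|y-y'\|_2 .
\end{equation}
Put $d_v=\deg_w(v)+W/n$, so that $\sum_vd_v\le(k+1)W$.

\begin{lemma}\label{lem:frac}
A deterministic polynomial-time algorithm computes $y\in\cP^V$ with
$\sum_ew_eF_e(y_e)\ge W(\LP(I)-2\eps)$. Its outputs $y,\tilde y$ on any two nonzero weight vectors
$w,\tilde w$ satisfy
\[
\sum_vd_v\|y_v-\tilde y_v\|_2\le2^{O(1/\eps^2)}\|w-\tilde w\|_1 .
\]
\end{lemma}

\begin{proof}
Let $\tau=\eps/(kq)$. Consider the Moreau envelope
$G_e(y)=\max_{z\in\cP^e}\{F_e(z)-\|y-z\|_2^2/(2\tau)\}$, with maximizer $P_e(y)$. It is
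standard~\cite{PB14} that $G_e$ is concave, that $\tau\nabla G_e(y)=P_e(y)-y$, and that this last
map is nonexpansive. By~\eqref{eq:Flip}, we have $F_e\le G_e\le F_e+\eps$ on $\cP^e$. Computing
$P_e$ is a quadratic program of constant size.

Start from uniform distributions and perform $T=\lceil(k+1)/(\tau\eps)\rceil$ simultaneous updates
\[
y_v\gets\mathrm{Proj}_{\cP}\bigl(y_v+z_v/d_v\bigr),\qquad
z_v=\sum_{e\ni v}w_e\,(P_e(y_e)-y_e)_v .
\]
This is projected gradient ascent on $G=\sum_ew_eG_e$ with step $\tau$ in the Euclidean norm
$\|y\|_d^2=\sum_vd_v\|y_v\|_2^2$. Since $\sum_ew_e\|y_e\|_2^2\le\|y\|_d^2$, the function $G$ is
$(1/\tau)$-smooth in this norm. After $T$ steps, the method is within
$\mathrm{diam}^2/(2\tau T)$ of the maximum~\cite[Theorem~3.1]{BT09}. Here
$\mathrm{diam}^2\le2(k+1)W$, so the error is at most $\eps W$. This proves the first claim.

For the second claim, mark the run on $\tilde w$ with tildes. Let $\Delta_i$ be the value of
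$\sum_vd_v\|y_v-\tilde y_v\|_2$ after $i$ steps. As $\cP$ has diameter $\sqrt2$, we have
$\|\tilde z_v\|_2\le\sqrt2\,\tilde d_v$. Therefore
\begin{align*}
d_v\|z_v/d_v-\tilde z_v/\tilde d_v\|_2
&\le\|z_v-\tilde z_v\|_2+\sqrt2\,|d_v-\tilde d_v|\\
&\le\sum_{e\ni v}\Bigl(w_e\sum_{u\in e}\|y_u-\tilde y_u\|_2+\sqrt2\,|w_e-\tilde w_e|\Bigr)
+\sqrt2\,|d_v-\tilde d_v|.
\end{align*}
Projection is nonexpansive, so summing over $v$ gives
$\Delta_{i+1}\le(k+1)\Delta_i+\sqrt2(2k+1)\|w-\tilde w\|_1$. Since $\Delta_0=0$, we obtain
$\Delta_T\le5(k+1)^T\|w-\tilde w\|_1$.
\end{proof}

\subsection{Rounding via Stable Folding}
A \emph{signature map} is a map $\sigma:V\to Q$ into a fixed finite set $Q$. Let
$L=\lceil k^2/\eps\rceil$. The \emph{folded instance} $I/\sigma$ has variable set $Q\times[L]$. A
constraint $e$ on $(v_1,\dots,v_j)$ is replaced by one constraint on
$((\sigma_{v_1},l_1),\dots,(\sigma_{v_j},l_j))$ for each tuple of distinct colors
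$l_1,\dots,l_j\in[L]$. These constraints have payoff $f_e$ and share the weight $w_e$ equally. The
colors ensure that no constraint repeats a variable.

To round, sample $\phi:Q\times[L]\to\Sigma$ with probability proportional to
$\exp(\lambda\val_{I/\sigma}(\phi))$, where $\lambda=|Q|L\log q/\eps$. Then choose independent
uniform colors $l_v$ and output $x_v=\phi(\sigma_v,l_v)$.

\begin{lemma}\label{lem:fold}
The output has expected value at least $\OPT(I/\sigma)-2\eps$. The runs on $(w,\sigma)$ and
$(\tilde w,\tilde\sigma)$ can be coupled so that they agree on every $v$ with
$\sigma_v=\tilde\sigma_v$, except on an event of probability at most
\[
\frac\lambda W\Bigl(2\|w-\tilde w\|_1+\sum_{v:\,\sigma_v\ne\tilde\sigma_v}\deg_w(v)\Bigr).
\]
\end{lemma}

\begin{proof}
The entropy of $\phi$ plus $\lambda\E\val_{I/\sigma}(\phi)$ equals the log partition function,
which is at least $\lambda\OPT(I/\sigma)$. The entropy is at most $\eps\lambda$, so $\phi$ loses at
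most $\eps$ in expectation. The colors in a constraint are distinct with probability at least
$1-\eps$, which accounts for a further loss of $\eps$.

Replacing $\sigma$ by $\tilde\sigma$ changes the value of each $\phi$ by at most
$W^{-1}\sum_{v:\sigma_v\ne\tilde\sigma_v}\deg_w(v)$. Then replacing $w$ by $\tilde w$ changes it by
at most $2\|w-\tilde w\|_1/W$. Let $a$ be the sum of these two bounds. Along the linear
interpolation between the two sets of values, the derivative of the law of $\phi$ has $\ell_1$ norm
at most $2\lambda a$. The total variation distance is thus at most $\lambda a$. Couple the choices
of $\phi$ optimally and use the same colors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp-alg}]
Compute $y$ by Lemma~\ref{lem:frac}. Let $h=\eps/(kq)$, choose a uniform shift
$\omega\in[0,h)^\Sigma$, and round with the signatures
\[
\sigma_v=\lfloor(y_v+\omega)/h\rfloor\in Q=\{0,\dots,\lceil1/h\rceil\}^\Sigma .
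\]
For each signature that occurs, give all of its folded variables the marginal of one variable with
that signature. By~\eqref{eq:Flip}, this changes each $F_e$ by at most $kqh=\eps$. Hence
$\LP(I/\sigma)\ge\LP(I)-3\eps$, and the expected value is at least $S_{\LP}(\LP(I)-3\eps)-2\eps$.

With a shared shift, $\Pr[\sigma_v\ne\tilde\sigma_v]\le\|y_v-\tilde y_v\|_1/h$.
Lemmas~\ref{lem:frac} and~\ref{lem:fold}, together with $\sum_vd_v\le(k+1)W$, now give a coupling
of the outputs with
\[
\E\sum_vd_v\one[x_v\ne\tilde x_v]\le2^{O(1/\eps^2)}\|w-\tilde w\|_1 .
\]
The Lipschitz bound follows from $d_v\ge W/n$.

On unweighted instances, we also overwrite each isolated variable with a fixed label. Deleting a
constraint is the same as setting its weight to zero, and it isolates at most $k$ variables. Every
nonisolated variable has $d_v\ge1$, so the last display bounds the sensitivity up to an additive
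$k$. If $m=1$, at most $k$ variables change in any case.
\end{proof}

\subsection{A Lower Bound}\label{sec:lp-lb}
Let $I_0$ have variables $V_0$, constraints $E_0$, and weights $\pi_C$. We may assume that the
weights are positive and sum to $1$. We first realize its LP solution on a torus.

\begin{lemma}\label{lem:torus}
There are an integer $r$, measurable maps $\ell_v:\T\to\Sigma$ for $v\in V_0$, and nonnegative
trigonometric polynomials $K_C$ on $\T^C$ with integral $1$ for $C\in E_0$, such that the following
hold.
\begin{enumerate}[(a)]
\item There are permutation matrices $P_{C,v}$ with
$K_C((\theta_v+P_{C,v}z)_{v\in C})=K_C(\theta)$ for all $\theta$ and all $z\in\T$.
\item $\sum_C\pi_C\int K_C(\theta)\,f_C((\ell_v(\theta_v))_{v\in C})\,d\theta\ge\LP(I_0)-\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a rational optimal LP solution $(y_v),(\nu_C)$ with common denominator $r$. Choose maps
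$a_v:[r]\to\Sigma$ and $a_C:[r]\to\Sigma^C$ that send the uniform distribution to $y_v$ and
$\nu_C$. For $v\in C$, the maps $i\mapsto a_v(i)$ and $i\mapsto a_C(i)_v$ take each value equally
often. So there is a permutation $\varsigma_{C,v}$ of $[r]$ with
$a_v(\varsigma_{C,v}(i))=a_C(i)_v$. Let $P_{C,v}$ move coordinate $i$ to position
$\varsigma_{C,v}(i)$.

Identify $\T$ with $[0,1)^r$ and put $\ell_v(z)=a_v(\arg\min_iz_i)$, breaking ties by index. If $z$
is uniform, then almost surely $\ell_v(P_{C,v}z)=a_C(\arg\min_iz_i)_v$ for every $v\in C$. These
labels thus have joint law $\nu_C$.

Let $\Phi$ be the product Fej\'er kernel on $\T$, and set
\[
K_C(\theta)=\int_\T\prod_{v\in C}\Phi(\theta_v-P_{C,v}z)\,dz .
\]
This is a nonnegative trigonometric polynomial, and translating $z$ proves (a). It is the density
of $(P_{C,v}z+\xi_v)_{v\in C}$, where the $\xi_v$ are independent with density $\Phi$. As the degree
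of $\Phi$ grows, $\xi_v\to0$ in probability. Each $\ell_v$ is locally constant on an open set of
full measure, so the probability that $\xi_v$ changes the label tends to zero. A large enough
degree gives (b).
\end{proof}

Next we choose the instance $H$. Replace each $v\in V_0$ by a cloud $U_v$ of
$N=\lfloor n/|V_0|\rfloor$ variables, and leave the remaining variables isolated. For each
$C\in E_0$, the instance has a multiset $E_C$ of constraints with payoff $f_C$ on tuples in
$\prod_{v\in C}U_v$. The following random construction is analyzed in Appendix~\ref{sec:hosts}.

\begin{lemma}\label{lem:host}
For every $\zeta\in(0,1)$ and every integer $D\ge2k/\zeta^2$, there is $\Delta$ such that for all
large $N$ the multisets $E_C$ can be chosen as follows. Each has size at most $DN$, the maximum
degree is at most $\Delta$, and the girth is greater than $2t$, where
$t=\lfloor\log N/(4\log(k^2\Delta))\rfloor$. Moreover, for every $C$ and all functions
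$\psi_v:U_v\to\mathbb C$ with $|\psi_v|\le1$,
\begin{equation}\label{eq:mixing}
\Bigl|\frac1{DN}\sum_{(u_v)\in E_C}\prod_{v\in C}\psi_v(u_v)
-\prod_{v\in C}\Bigl(\frac1N\sum_{u\in U_v}\psi_v(u)\Bigr)\Bigr|\le4^k\zeta .
\end{equation}
\end{lemma}

\paragraph{The Planting.}
Let $K_*\ge1$ be an upper bound on all the $K_C$, and let $p_*=1/(2K_*)$. For $e\in E_C$, define
\[
\omega_C=\eps+(1-\eps)K_C,\qquad p_e=p_*\pi_C\,\omega_C(\theta_e),\qquad
g_e=p_*\pi_C(1-\eps)K_C(\theta_e).
\]
Then $p_{\min}:=\eps p_*\min_C\pi_C\le p_e\le1/2$. Differentiating Lemma~\ref{lem:torus}(a) in one
coordinate of $z$ gives (P1). Property (P2) holds with
\[
\rho=\frac{(1-\eps)K_*}{\eps+(1-\eps)K_*}<1,
\]
and (P3) holds for some constant $B$. These constants depend only on $I_0$ and $\eps$.

We now show that the value of an assignment is determined by finitely many correlations. Let
$\hat\omega_C(\kappa)$, for $\kappa\in(\Z^r)^C$, be the Fourier coefficients of $\omega_C$. Only
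finitely many are nonzero, and $\hat\omega_C(0)=1$. Define
\begin{align*}
\mu_{v,a,\kappa}(x,\theta)&=\frac1N\sum_{u\in U_v}\one[x_u=a]\,\chi_\kappa(\theta_u),\\
\mathcal V(x,\theta)&=\sum_{C\in E_0}\pi_C\sum_{a\in\Sigma^C}f_C(a)
\sum_{\kappa}\hat\omega_C(\kappa)\prod_{v\in C}\mu_{v,a_v,\kappa_v}(x,\theta).
\end{align*}
The number $\mathcal V$ is real because each $\omega_C$ is real.

\begin{lemma}\label{lem:value}
There are constants $\zeta,D,\eta$ for which the following holds with probability $1-o(1)$. For
both $w=Y$ and $w=\eta\one+(1-\eta)Y$, and for every assignment $x$, we have
$|\val_w(x)-\mathcal V(x,\theta)|\le\eps$.
\end{lemma}

\begin{proof}
In this proof, the constants in $O(\cdot)$ do not depend on $\zeta$ or $D$. Put
$T_w(x)=(p_*DN)^{-1}\sum_ew_ef_e(x)$. For fixed $x$,
\[
\E[T_Y(x)\mid\theta]=\sum_C\frac{\pi_C}{DN}\sum_{e\in E_C}\omega_C(\theta_e)f_e(x).
\]
Expand $\omega_C$ in characters and $f_C$ in products of indicators. Applying~\eqref{eq:mixing}
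with $\psi_v(u)=\one[x_u=a_v]\chi_{\kappa_v}(\theta_u)$ shows that this expectation is
$\mathcal V(x,\theta)+O(\zeta)$.

Given $\theta$, Hoeffding's inequality shows that $T_Y(x)$ deviates from its mean by more than
$\zeta$ with probability at most $2\exp(-2\zeta^2p_*^2DN/|E_0|)$. If $D$ is large in terms of
$\zeta$, a union bound covers all $q^n$ assignments. With $\eta=\zeta p_*/|E_0|$, the floor changes
$T_w$ by at most $\zeta$. Thus $T_w(x)=\mathcal V(x,\theta)+O(\zeta)$ for all $x$, with probability
$1-o(1)$.

Repeat the argument with every payoff replaced by $1$. For $\kappa\ne0$, the cloud averages of
$\chi_\kappa(\theta_u)$ tend to zero in probability. We get $W/(p_*DN)=1+O(\zeta)$ with probability
$1-o(1)$. Since $\mathcal V=O(1)$, dividing the two estimates proves the lemma for small enough
$\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp-lb}]
Fix the parameters of Lemma~\ref{lem:value}, and let $\delta=\log(1/\rho)/(8\log(k^2\Delta))$. Then
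$\rho^t=O(n^{-2\delta})$. Suppose that $\A$ has average sensitivity at most $n^\delta$ on all
subinstances of $H$, or pointwise Lipschitz constant at most $n^\delta$ on $[\eta,1]^E$. Run it on
$w=Y$ or on $w=\eta\one+(1-\eta)Y$, respectively, and let $x$ be its output.

\paragraph{The Optimum.}
Let $x^*_u=\ell_v(\theta_u)$ for $u\in U_v$. By the law of large numbers,
$\mu_{v,a,\kappa}(x^*,\theta)\to\int\one[\ell_v=a]\chi_\kappa$ in probability. Hence
\[
\mathcal V(x^*,\theta)\to\sum_C\pi_C\int\omega_C(\theta)\,f_C((\ell_v(\theta_v))_{v\in C})\,d\theta
\ge\LP(I_0)-2\eps .
\]
By Lemma~\ref{lem:value}, $\OPT(H,w)\ge\LP(I_0)-4\eps$ with probability $1-o(1)$.

\paragraph{The Algorithm.}
Since the girth exceeds $2t$, Theorem~\ref{thm:decor} applies with $R=1$ and
$n_t\le(k\Delta)^t\le\sqrt N$. Lemma~\ref{lem:inf} gives $\Inf=O(n^{1+\delta})$. For every
$\kappa\ne0$, we obtain
\[
\E|\mu_{v,a,\kappa}(x,\theta)|^2=O(n^{-1/2}+n^{-\delta}).
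\]
All the $\mu$'s have absolute value at most $1$. So the terms of $\mathcal V(x,\theta)$ with some
$\kappa_v\ne0$ contribute $o(1)$ in expectation. The remaining terms sum to
\[
\sum_C\pi_C\sum_{a\in\Sigma^C}f_C(a)\prod_{v\in C}\mu_{v,a_v,0}.
\]
This is the expected value in $I_0$ of the assignment that independently gives each $v$ the label
$a$ with probability $\mu_{v,a,0}$. It is at most $\OPT(I_0)$. By Lemma~\ref{lem:value},
\[
\E\val_w(x)\le\OPT(I_0)+\eps+o(1),
\]
uniformly over $\A$.

An $(\LP(I_0)-4\eps,\OPT(I_0)+2\eps)$-approximation would have expected value at least
$\OPT(I_0)+2\eps-o(1)$ on this random input. So $\A$ is not such an approximation when $n$ is
large. Replacing $\eps$ by $\eps/4$ proves the theorem.
\end{proof}

\subsection{Consequences}\label{sec:consequences}
\begin{corollary}\label{cor:dichotomy}
Let $0<c<1$. The stability bounds of Theorem~\ref{thm:lp-alg} are attainable for
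$(c,s)$-approximation if $s<S_{\LP}(c)$, and for every approximation ratio below $\alpha_{\LP}$.
The lower bounds of Theorem~\ref{thm:lp-lb} hold for $(c,s)$-approximation if $s>S_{\LP}(c)$, and
for every approximation ratio above $\alpha_{\LP}$.
\end{corollary}

\begin{proof}
We use the continuity of $S_{\LP}$ at $c$. If $s<S_{\LP}(c)$, then $S_{\LP}(c-\eps)-\eps\ge s$ for
small $\eps$. If $s>S_{\LP}(c)$, then some $I_0$ has $\LP(I_0)>c$ and $\OPT(I_0)<s$, and we apply
Theorem~\ref{thm:lp-lb} with small $\eps$.

Since $S_{\LP}(c)\ge\alpha_{\LP}c$, the algorithm has expected value at least
$\alpha_{\LP}\OPT-2\eps$. A random assignment shows that $\OPT$ is bounded below by a positive
constant depending on $\F$, so every ratio below $\alpha_{\LP}$ is attained. If
$\alpha>\alpha_{\LP}$, choose $I_0$ and $\eps$ with $\alpha(\LP(I_0)-\eps)\ge\OPT(I_0)+\eps$.
Theorem~\ref{thm:lp-lb} then applies to every algorithm with ratio $\alpha$.
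\end{proof}

The CSP entries of Table~\ref{tab:thresholds} follow from known integrality gaps. For Max-Cut,
Max-E3LIN, Max-E3SAT, and unique games, uniform marginals give $\LP=1$ on every instance. The
threshold is then the ratio of a random assignment, as witnessed by large cliques for Max-Cut and
by all constraints on one tuple for the other three. The gaps for Max-DiCut and Max-2SAT are $1/2$
and $3/4$~\cite{Tre98,FMW25,GW94}. Three-terminal cut uses the payoffs $\one[x_u=x_v]$ and, for
edges to terminal $a$, $\one[x_u=a]$. The quantity $W(1-\LP)$ is the simplex relaxation, whose gap
is $12/11$~\cite{KKSTY04}. Theorems~\ref{thm:lp-alg} and~\ref{thm:lp-lb} apply directly.

For vertex cover we use the reduction of Feige et al.~\cite{FGLSS96}.

\begin{corollary}\label{cor:vc}
For every $\gamma\in(0,1)$, every algorithm that outputs a vertex cover of expected size at most
$2-\gamma$ times the minimum has sensitivity $n^{\Omega_\gamma(1)}$ under edge deletion, even on
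$n$-vertex graphs of maximum degree $O_\gamma(1)$.
\end{corollary}

\begin{proof}
Let $\eps=\gamma/4$ and choose $k$ with $2^{1-k}\le\eps$. Consider the Boolean payoffs
$\one[x\in\{z,\bar z\}]$ for $z\in\{0,1\}^k$, where $\bar z$ is the complement of $z$. The instance
containing all of them on one tuple has $\LP=1$ and $\OPT=2^{1-k}$. Theorem~\ref{thm:lp-lb} gives an
instance $H$ of degree at most $\Delta$ that is $n^\delta$-hard for $(1-\eps,2\eps)$.

For a subinstance $Y$ with $m_Y$ constraints, define a graph $G_Y$. Its vertices are the pairs
$(e,z)$, where $e$ is a constraint of $H$ and $z$ is one of its two satisfying assignments. Two
vertices are adjacent if both constraints are present in $Y$ and their assignments conflict. This
graph has $\Theta(n)$ vertices and degree at most $2k\Delta$. Its minimum vertex cover has size
$(2-\OPT(Y))m_Y$.

Given a cover $U$, the uncovered pairs $(e,z)$ with $Y_e=1$ are mutually consistent. Follow them,
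and set all other variables to $0$. This satisfies at least $2m_Y-|U|$ constraints. If
$\OPT(Y)\ge1-\eps$, the expected value is at least $2-(2-\gamma)(1+\eps)\ge2\eps$.

Deleting a constraint deletes at most $4k\Delta$ edges. If the cover changes from $U$ to $U'$, at
most $k(|U\triangle U'|+1)$ variables change. A cover algorithm of sensitivity $K$ thus gives a
$(1-\eps,2\eps)$-approximation of sensitivity at most $k(4k\Delta K+1)$. Hence
$K=\Omega(n^\delta)$.
\end{proof}

\section{Semidefinite Programming}\label{sec:sdp}
We now show that sensitivity $\tilde O(\sqrt n)$ suffices for the SDP guarantee and that no smaller
power of $n$ does.

\begin{theorem}\label{thm:sdp-alg}
For every $\eps>0$, there is a polynomial-time algorithm whose output on an unweighted instance $I$
has expected value at least $S_{\SDP}(\SDP(I)-\eps)-\eps$, and whose sensitivity is
$O(\sqrt{n\log(nm)})$.
\end{theorem}

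\begin{theorem}\label{thm:sdp-lb}
For every $\gamma\in(0,1/2)$ and every sufficiently small $\beta>0$, there is $\eta>0$ such that for
all large $n$, some bounded-degree Max-Cut instance on $n$ vertices is $n^{1/2-\gamma}$-hard for
$(\frac12+\beta,\frac12+\beta^{1+\gamma})$ with floor $\eta$.
\end{theorem}

Charikar and Wirth~\cite{CW04} round any Max-Cut SDP solution of value $\frac12+\beta$ to a cut of
value $\frac12+\Omega(\beta/\log(1/\beta))$. Thus
$\frac12+\beta^{1+\gamma}<S_{\SDP}(\frac12+\beta)$ for small $\beta$, and
Theorem~\ref{thm:sdp-alg} solves the problem in Theorem~\ref{thm:sdp-lb} with sensitivity
$O(\sqrt{n\log n})$.

\subsection{Obtaining a Stable Vector Solution}
We use the robustness theorem of Raghavendra and Steurer. Appendix~\ref{sec:robust} gives a proof
of the form we need.

\begin{lemma}[\cite{RS09}]\label{lem:robust}
For every $\eps>0$, there is $\xi\in(0,1)$, depending only on $\eps,k,q$, such that every
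$3\xi$-feasible vector solution of a weighted instance $I$ has value at most $\SDP(I)+\eps$.
\end{lemma}

Assume $\eps<1/10$ and $n,m\ge2$. Fix this $\xi$, and let $d_v$ now be the degree of $v$. Let
$\mathcal K$ be the compact convex set of Gram matrices of families $b_0,(b_{v,a})$ in which $b_0$
is a unit vector and, for each $v$, the vectors $b_{v,a}$ are pairwise orthogonal and sum to $b_0$.
Every $0$-feasible solution has this form after we redefine the vectors of isolated variables.

For $X\in\mathcal K$, let $Z(X)$ be the matrix indexed by $V\times\Sigma$ with entries
$\sqrt{d_ud_v}\langle b_{u,a},b_{v,a'}\rangle$. Its trace is $\sum_vd_v\le km$ for every $X$. With
$\Ent(Z)=-\tr(Z\log Z)$, define
\[
F_e(X)=\max_\nu\Bigl\{\E_\nu f_e-\frac{\|X_e-M(\nu)\|_{\max}}{\eps\xi}\Bigr\},\qquad
\Psi(X)=\sum_eF_e(X)+\Lambda\Ent(Z(X)),\qquad \Lambda=\frac{\eps}{k\log(nq)} .
\]
Each $F_e$ is concave and takes values in $[-2/(\eps\xi),1]$. Using the ellipsoid method, the
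algorithm finds $X\in\mathcal K$ with $\Psi(X)\ge\max_{\mathcal K}\Psi-\eps$.

\begin{lemma}\label{lem:vectors}
The computed matrix $X$ has the following properties.
\begin{enumerate}[(a)]
\item There are distributions $\nu_e$ of value at least $\SDP(I)-2\eps$ such that
$\|X_e-M(\nu_e)\|_{\max}\le\xi$ for all but $2\eps m$ constraints.
\item Let $\tilde X$ be the matrix computed on $I-e_0$. On the variables with $d_v>0$, the matrices
$X$ and $\tilde X$ can be realized by vectors with
$\sum_vd_v\sum_a\|b_{v,a}-\tilde b_{v,a}\|_2^2=O(\log(nm))$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\mathcal K$, the entropy varies by at most $km\log(nq)$. Hence
$m^{-1}\sum_eF_e(X)\ge\SDP(I)-2\eps$. Let $\nu_e$ attain the maximum in $F_e(X)$. These
distributions have the required value. The mean of $\|X_e-M(\nu_e)\|_{\max}$ is at most
$(1+2\eps)\eps\xi$, so Markov's inequality proves (a).

For (b), let $\tilde\Psi$ be the objective of $I-e_0$. We first compare $\Psi$ and $\tilde\Psi$ at
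an arbitrary point of $\mathcal K$, realized in $\R^{nq}$. The matrix $Z$ has the same eigenvalues
as $\sum_vd_v\sum_ab_{v,a}b_{v,a}^\top$. Deleting $e_0$ subtracts from this sum a positive
semidefinite matrix of trace $|e_0|$. So the sorted eigenvalues decrease by amounts $\delta_i\ge0$
with $\sum_i\delta_i=|e_0|\in[1,k]$. The function $\varphi(z)=-z\log z$ is subadditive and has
derivative at least $-1-\log(km)$ on $(0,km]$. The old entropy minus the new one therefore lies
between $-k(1+\log(km))$ and $\sum_i\varphi(\delta_i)\le k\log(nq)$. It follows that
$|\Psi-\tilde\Psi|=O(\Lambda\log(nm))$ on $\mathcal K$. Thus both $X$ and $\tilde X$ maximize $\Psi$
up to an additive $O(\Lambda\log(nm))$.

Put $Z_1=Z(X)$, $Z_2=Z(\tilde X)$, and $\bar Z=(Z_1+Z_2)/2$, using the degrees of $I$ throughout.
Evaluating $\Psi$ at $(X+\tilde X)/2$ and using the concavity of the $F_e$ gives
\[
\KL(Z_1\|\bar Z)+\KL(Z_2\|\bar Z)=2\Ent(\bar Z)-\Ent(Z_1)-\Ent(Z_2)=O(\log(nm)),
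\]
where $\KL(A\|B)=\tr A(\log A-\log B)$. If $A,B$ are positive semidefinite matrices of equal trace
with eigenpairs $(\alpha_i,u_i)$ and $(\beta_j,v_j)$, then
\begin{align*}
\KL(A\|B)&=\sum_{i,j}\langle u_i,v_j\rangle^2
\Bigl(\alpha_i\log\frac{\alpha_i}{\beta_j}-\alpha_i+\beta_j\Bigr)\\
&\ge\sum_{i,j}\langle u_i,v_j\rangle^2\bigl(\sqrt{\alpha_i}-\sqrt{\beta_j}\bigr)^2
=\|A^{1/2}-B^{1/2}\|_F^2 .
\end{align*}
By the triangle inequality, $\|Z_1^{1/2}-Z_2^{1/2}\|_F^2=O(\log(nm))$. Take $b_{v,a}$ and
$\tilde b_{v,a}$ to be the $(v,a)$ columns of these two square roots, divided by $\sqrt{d_v}$.
\end{proof}

\subsection{Rounding via Random Projection}
\begin{proof}[Proof of Theorem~\ref{thm:sdp-alg}]
Let $r=\lceil2(kq+1)^2/(\eps\xi)^2\rceil$ and $h=\xi/(3\sqrt r)$. Realize $X$ by vectors, and draw a
matrix $\Gamma$ with $r$ rows and independent $N(0,1/r)$ entries. For each $v$, clip the coordinates
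of $(\Gamma b_{v,a})_{a\in\Sigma}\in\R^{rq}$ to $[-2,2]$. Let $\sigma_v$ be the index of the cell
containing the result in a uniformly shifted grid of width $h$. There are $O(1)$ possible
signatures. Round by Lemma~\ref{lem:fold}, and overwrite isolated variables with a fixed label.

\paragraph{Approximation Guarantee.}
For vectors of norm at most $1$, the inner product $\langle\Gamma b,\Gamma b'\rangle$ has mean
$\langle b,b'\rangle$ and variance at most $2/r$. By Chebyshev's inequality, projection changes some
entry of a given $X_e$ by more than $\xi$ with probability at most $\eps^2$. Call $e$ \emph{good} if
this does not happen and $\|X_e-M(\nu_e)\|_{\max}\le\xi$. With probability at least $1-\eps$, all
but $3\eps m$ constraints are good. Condition on this event, and let $I'$ consist of the good
constraints.

The projected vectors in a good constraint have norm at most $2$, so they are not clipped. Replacing
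them by the centers of their cells changes each inner product by at most $\xi$. Thus $\Gamma b_0$,
the cell centers, and the $\nu_e$ form a $3\xi$-feasible solution of $I'/\sigma$ with value at least
$\SDP(I)-5\eps$. Lemma~\ref{lem:robust} gives $\SDP(I'/\sigma)\ge\SDP(I)-6\eps$. Also
$\OPT(I/\sigma)\ge\OPT(I'/\sigma)-3\eps$. After accounting for rounding and conditioning, the
expected value is at least $S_{\SDP}(\SDP(I)-6\eps)-6\eps$.

\paragraph{Sensitivity.}
The law of the signatures depends only on the Gram matrix. We may therefore use the vectors of
Lemma~\ref{lem:vectors}(b) in the two runs, with the same $\Gamma$ and the same shift. Let
$V^+=\{v:d_v>0\}$ and $s_v^2=\sum_a\|b_{v,a}-\tilde b_{v,a}\|_2^2$. For $v\in V^+$,
\[
\Pr[\sigma_v\ne\tilde\sigma_v]\le h^{-1}\sum_a\E\|\Gamma(b_{v,a}-\tilde b_{v,a})\|_1=O(s_v).
\]
By Cauchy--Schwarz,
\[
\sum_{v\in V^+}s_v=O\bigl(\sqrt{n\log(nm)}\bigr),\qquad
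\sum_{v\in V^+}d_vs_v=O\bigl(\sqrt{m\log(nm)}\bigr).
\]
The exceptional event of Lemma~\ref{lem:fold} thus has probability $O(\sqrt{\log(nm)/m})$. On that
event, at most $|V^+|\le\min(n,km)\le\sqrt{knm}$ variables change. Otherwise, only variables with a
changed signature and at most $k$ newly isolated variables change. The expected total is
$O(\sqrt{n\log(nm)})$.
\end{proof}

\subsection{A Matching Lower Bound}
To obtain the exponent $1/2$, we need walks of length nearly $\log_Dn$. At this length we allow
several walks with the same endpoints. The following lemma is proved in Appendix~\ref{sec:hosts}.

\begin{lemma}\label{lem:graph}
Let $J=\lceil3/\gamma\rceil$, let $D\ge2J$ be an integer, and put
$t=\lfloor(1-\gamma)\log n/\log(2D)\rfloor$. For all large $n$, there is an $n$-vertex graph with
maximum degree at most $2D$ and girth greater than $t$ in which any two vertices are joined by at
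most $(2J)^t$ paths of length $t$. Moreover, for all $\psi,\psi':V\to\mathbb C$ bounded by $1$,
\[
\Bigl|\sum_{(u,v):\,uv\in E}\psi(u)\psi'(v)-\frac Dn\sum_u\psi(u)\sum_v\psi'(v)\Bigr|
\le C_0\sqrt D\,n,
\]
where the first sum is over ordered pairs and $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sdp-lb}]
Use this graph, with $D$ chosen below, and let $\eta=D^{-1/2}$. On $\T=\R/\Z$, take
\[
p_{uv}=\tfrac12+g_{uv},\qquad g_{uv}=-4\beta\cos2\pi(\theta_u-\theta_v).
\]
For $\beta\le1/24$, this is a $(12\beta,2)$-planting with $p_{\min}\ge1/3$. For $x\in\{\pm1\}^V$, put
$\mu_j(x)=n^{-1}\sum_ux_u\chi_j(\theta_u)$. Let $w$ be $Y$ or $\eta\one+(1-\eta)Y$.

There are at most $Dn$ edges. By Hoeffding's inequality with a union bound over the $2^n$ cuts, and
then by Lemma~\ref{lem:graph}, with probability $1-o(1)$ every $x$ satisfies
\[
\sum_{uv\in E}w_{uv}x_ux_v=\sum_{uv\in E}p_{uv}x_ux_v+O(\sqrt D\,n)
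=\frac{Dn}4\bigl(\mu_0(x)^2-8\beta|\mu_1(x)|^2\bigr)+O(\sqrt D\,n).
\]
The implied constants are absolute. Since $\mu_1(\one)\to0$ in probability, taking $x=\one$ gives
$W=Dn/4+O(\sqrt D\,n)$. So for an absolute constant $C_1\ge1$ and large $D$, with probability
$1-o(1)$ every $x$ satisfies
\begin{equation}\label{eq:cut}
\Bigl|\val_w(x)-\Bigl(\frac12-\frac{\mu_0(x)^2}2+4\beta|\mu_1(x)|^2\Bigr)\Bigr|\le C_1D^{-1/2}.
\end{equation}
Choose $D=\lceil4C_1^2\beta^{-2-2\gamma}\rceil$, so that the error is at most $\beta^{1+\gamma}/2$.

The cut $x_u=\operatorname{sign}\cos2\pi\theta_u$ has $\mu_0\to0$ and $\mu_1\to2/\pi$ in probability.
As $16/\pi^2>3/2$, the optimum is at least $\frac12+\beta$ with probability $1-o(1)$.
By~\eqref{eq:cut}, the output $x$ of a $(\frac12+\beta,\frac12+\beta^{1+\gamma})$-approximation must
then satisfy
\[
\E|\mu_1(x)|^2\ge\beta^\gamma/8-o(1).
\]
Suppose that the algorithm has average sensitivity or pointwise Lipschitz constant at most $K$, in
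the sense of Lemma~\ref{lem:inf}. Apply Theorem~\ref{thm:decor} to both labels, with $U=V$,
$n_t\le(2D)^t\le n^{1-\gamma}$, and $R\le2(2J)^t$. With constants now depending on $\beta$ and
$\gamma$, we get
\[
\E|\mu_1(x)|^2=O\bigl(n^{-\gamma}+(24J\beta)^tK\bigr).
\]
Hence $K=\Omega(n^a)$, where $a=(1-\gamma)\log(1/(24J\beta))/\log(2D)$. As $\beta\to0$, this exponent
tends to $(1-\gamma)/(2+2\gamma)$, which is greater than $1/2-\gamma$.
\end{proof}

\section{Conclusion}
For every Max-CSP, the basic LP marks the point where the best possible sensitivity and Lipschitz
constant jump from constant to polynomial. The guarantee of the basic SDP costs sensitivity
$\tilde O(\sqrt n)$, and this exponent is optimal in general.

Several questions remain. The exponent $\delta$ in Theorem~\ref{thm:lp-lb} depends on the instance
and on $\eps$, and we do not know whether this is necessary. In particular, can sensitivity
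$n^{0.01}$ beat ratio $1/2$ for Max-Cut? We also do not know whether beating the basic SDP always
requires sensitivity $n^{1/2+\Omega(1)}$. Finally, our planting uses a small amount of noise, so the
exact threshold for satisfiable instances is open.

\begin{thebibliography}{KKSTY04}
\small
\bibitem[AK07]{AK07} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite
programs. STOC, 2007.
\bibitem[AS80]{AS80} M.~Aizenman and B.~Simon. Local Ward identities and the decay of correlations
in ferromagnets. \emph{Comm. Math. Phys.}, 1980.
\bibitem[BT09]{BT09} A.~Beck and M.~Teboulle. A fast iterative shrinkage-thresholding algorithm for
linear inverse problems. \emph{SIAM J. Imaging Sci.}, 2009.
\bibitem[CHK16]{CHK16} K.~Censor-Hillel, E.~Haramaty, and Z.~Karnin. Optimal dynamic distributed
MIS. PODC, 2016.
\bibitem[CW04]{CW04} M.~Charikar and A.~Wirth. Maximizing quadratic programs: extending
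Grothendieck's inequality. FOCS, 2004.
\bibitem[FGLSS96]{FGLSS96} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy.
Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 1996.
\bibitem[FHY26]{FHY26} N.~Fleming, M.~Hopkins, and Y.~Yoshida. Sensitivity and locality lower bounds
via low-soundness label cover. arXiv:2604.02582.
\bibitem[FMW25]{FMW25} Y.~Fei, D.~Minzer, and S.~Wang. A dichotomy theorem for multi-pass streaming
CSPs. arXiv:2509.11399.
\bibitem[FY26]{FY26} N.~Fleming and Y.~Yoshida. Sensitivity lower bounds for approximation
algorithms. SODA, 2026. arXiv:2411.02744.
\bibitem[GW94]{GW94} M.~Goemans and D.~Williamson. New 3/4-approximation algorithms for the maximum
satisfiability problem. \emph{SIAM J. Discrete Math.}, 1994.
\bibitem[GW95]{GW95} M.~Goemans and D.~Williamson. Improved approximation algorithms for maximum cut
and satisfiability problems using semidefinite programming. \emph{J. ACM}, 1995.
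\bibitem[HRS16]{HRS16} M.~Hardt, B.~Recht, and Y.~Singer. Train faster, generalize better: stability
of stochastic gradient descent. ICML, 2016.
\bibitem[KKSTY04]{KKSTY04} D.~Karger, P.~Klein, C.~Stein, M.~Thorup, and N.~Young. Rounding
algorithms for a geometric embedding of minimum multiway cut. \emph{Math. Oper. Res.}, 2004.
\bibitem[KY23]{KY23} S.~Kumabe and Y.~Yoshida. Lipschitz continuous algorithms for graph problems.
FOCS, 2023.
\bibitem[LVYZ24]{LVYZ24} Q.~C. Liu, G.~Velegkas, Y.~Yoshida, and F.~Zhou. Pointwise Lipschitz
continuous graph algorithms. arXiv:2405.08938.
\bibitem[MT07]{MT07} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. FOCS,
2007.
\bibitem[PB14]{PB14} N.~Parikh and S.~Boyd. Proximal algorithms. \emph{Found. Trends Optim.}, 2014.
\bibitem[Rag08]{Rag08} P.~Raghavendra. Optimal algorithms and inapproximability results for every
CSP? STOC, 2008.
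\bibitem[RS09]{RS09} P.~Raghavendra and D.~Steurer. How to round any CSP. FOCS, 2009.
\bibitem[Sin11]{Sin11} A.~Singer. Angular synchronization by eigenvectors and semidefinite
programming. \emph{Appl. Comput. Harmon. Anal.}, 2011.
\bibitem[STV26]{STV26} N.~G. Singer, M.~Tulsiani, and S.~Velusamy. Optimal single-pass streaming
lower bounds for approximating CSPs. arXiv:2604.08731.
\bibitem[Tre98]{Tre98} L.~Trevisan. Parallel approximation algorithms by positive linear
programming. \emph{Algorithmica}, 1998.
\bibitem[VY21]{VY21} N.~Varma and Y.~Yoshida. Average sensitivity of graph algorithms. SODA, 2021.
\bibitem[Wei06]{Wei06} D.~Weitz. Counting independent sets up to the tree threshold. STOC, 2006.
\bibitem[WY26]{WY26} C.~Wang and Y.~Yoshida. Stability dichotomies for Boolean constraint
satisfaction problems. arXiv:2609.32357.
\bibitem[Yos11]{Yos11} Y.~Yoshida. Optimal constant-time approximation algorithms and
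(unconditional) inapproximability results for every bounded-degree CSP. STOC, 2011.
\bibitem[YZ26]{YZ26} Y.~Yoshida and Z.~Zhang. Sensitivity lower bounds via locally testable codes.
arXiv:2606.31657.
\end{thebibliography}

\appendix
\section{Additional Tools}\label{sec:tools}
\subsection{Random Constructions}\label{sec:hosts}
A complex function bounded by $1$ is a combination of four $[0,1]$-valued functions with
coefficients $\pm1,\pm\mathrm i$. Each of those is an average of indicators of its level sets. It
therefore suffices to prove the mixing estimates for indicators, at the cost of a factor $4$ per
function.

\begin{proof}[Proof of Lemma~\ref{lem:host}]
For each $C$, draw $DN$ independent uniform tuples from $\prod_{v\in C}U_v$. By Hoeffding's
inequality, the fraction lying in a given product set deviates from its mean by more than $\zeta/2$
with probability at most $2\exp(-\zeta^2DN/2)\le2\exp(-kN)$. There are at most $2^{kN}$ product sets
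for each $C$. So with probability $1-o(1)$, no such deviation occurs.

Let $\Delta=\lceil8k|E_0|^2D/\zeta\rceil$. Delete every constraint that contains a variable of degree
greater than $\Delta$ or lies on a cycle of length at most $2t$. A variable of a given constraint
belongs to at most $|E_0|D$ other constraints in expectation. By Markov's inequality, the expected
number of deletions of the first kind is at most $|E_0|DN\cdot k|E_0|D/\Delta\le\zeta DN/8$.

A cycle of length $l$ is specified by $l$ constraints and two positions in each. It requires $l$
independent coincidences, each of probability at most $1/N$. The expected number of such cycles is
at most $(k^2|E_0|D)^l$, which is at most $\sqrt N$ for $l\le2t$. So the expected number of deletions
of the second kind is $o(N)$. With probability at least $3/4-o(1)$, at most $\zeta DN/2$ constraints
are deleted in total. The error on product sets is then at most $\zeta$.
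\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Start with $G(n,D/n)$. For $A,B\subseteq V$, the number of ordered adjacent pairs in $A\times B$ is a
sum of independent variables in $[0,2]$. Its variance is at most $2Dn$, and its mean is within $D$ of
$D|A||B|/n$. By Bernstein's inequality and a union bound over the $4^n$ pairs of sets, all deviations
are $O(\sqrt D\,n)$ with probability $1-o(1)$, with an absolute constant.

Next consider sequences of $J$ paths of length $t$ with common endpoints, in which each path has an
edge absent from the earlier ones. We bound their expected number by summing over such sequences in
the complete graph, with weight $D/n$ for each distinct edge. The first path contributes at most
$nD^t\le n^{2-\gamma}$. Trace each later path from its start. At each step there are at most $2J$ old
edges to follow, and the new edges have total weight at most $D$. The last new edge must end at one
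of the at most $J(t+1)$ vertices of the earlier paths. So each later path contributes at most
\[
t\cdot\frac{J(t+1)D}n\cdot(D+2J)^{t-1}\le Jt(t+1)\,n^{-\gamma}.
\]
The expected number of sequences is at most $n^{2-\gamma J}(\log n)^{O(J)}=o(1)$. If there is no such
sequence, then all paths of length $t$ between two given vertices lie in a union of fewer than $J$
paths. That union has maximum degree at most $2J$, so there are at most $(2J)^t$ of these paths.

Finally, delete all edges that have an endpoint of degree greater than $2D$ or lie on a cycle of
length at most $t$. By Chebyshev's inequality, the expected number of edges of the first kind is at
most $(Dn/2)(2/D)=n$. For the second kind it is at most $\sum_{l\le t}D^l=o(n)$. With probability at
least $3/4-o(1)$, at most $4n$ edges are deleted. This preserves the mixing estimate and creates no
new paths.
\end{proof}

\subsection{Robustness of the Basic SDP}\label{sec:robust}
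\begin{proof}[Proof of Lemma~\ref{lem:robust}]
Here $o(1)$ denotes a quantity that tends to zero with $\xi$, uniformly over instances. Discard
isolated variables and normalize $b_0$. For each $v$, the $q$ bounded vectors $b_{v,a}$ are pairwise
orthogonal and sum to $b_0$, up to errors $o(1)$. By compactness in dimension $q+1$, we can move them
by $o(1)$, keeping $b_0$ fixed, so that these identities hold exactly. We still have
$\|X_e-M(\nu_e)\|_{\max}=o(1)$.

Extend $M$ linearly to signed measures. Put $y_v(a)=\langle b_0,b_{v,a}\rangle$ and
$c_{uv}(a,a')=\langle b_{u,a},b_{v,a'}\rangle-y_u(a)y_v(a')$. Each $c_{uv}$ has zero row and column
sums. Hence the signed measure
\[
x\mapsto\prod_{v\in e}y_v(x_v)
+\sum_{\{u,v\}\subseteq e}c_{uv}(x_u,x_v)\prod_{v'\in e\setminus\{u,v\}}y_{v'}(x_{v'})
\]
has moment matrix $X_e$. Thus $X_e-M(\nu_e)$ lies in the image of $M$. Since $M$ is a fixed
finite-dimensional linear map for each arity, there is a signed measure $\nu'_e$ with
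$M(\nu'_e)=X_e$ and $\|\nu'_e-\nu_e\|_1=o(1)$. Its total mass is $\|b_0\|^2=1$.

Now mix each $\nu'_e$ with the uniform distribution, and mix the global Gram matrix with the moment
matrix of a uniformly random assignment, using one common mixing weight. A weight of $o(1)$ makes
all the measures nonnegative. The result is a $0$-feasible solution whose value differs from the
original by $o(1)$.
\end{proof}

\end{document}
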